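# Braided compact quantum groups of simple Lie type: existence and classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kasprzak, Meyer, Roy and Woronowicz constructed braided quantum groups $\mathrm{SU}_q(2)$ over the circle for complex $q\ne0$. We extend their theorem to every simply connected compact simple Lie group $G$ and every compact abelian group with a bicharacter, and we prove a converse. Every non-Kac braided compact quantum group with the fusion rules and dimensions of $G$ belongs to our family, and determines its parameters up to a diagram automorphism. For the trivial base group, this extends the Neshveyev–Yamashita classification from $\mathrm{SU}(n)$ to all simple Lie types.

## 1. Introduction

Let $S$ be a compact abelian group with dual group $\Gamma$, and let $\beta:\Gamma\times\Gamma\to\mathbb T$ be a bicharacter. The twisted tensor product $A\boxtimes A'$ of two $S$-C\*-algebras is generated by copies $j_1(A)$ and $j_2(A')$ with
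$$j_1(a)j_2(b)=\beta(\deg a,\deg b)\,j_2(b)j_1(a)$$
for homogeneous $a,b$. A *braided compact quantum group* over $(S,\beta)$ is a unital $S$-C\*-algebra $A$ with an equivariant coassociative unital \*-homomorphism $\Delta:A\to A\boxtimes A$ such that $j_1(A)\Delta(A)$ and $\Delta(A)j_2(A)$ have dense span [KMRW, MRW]. Its representations live on $\Gamma$-graded Hilbert spaces and coincide with those of an ordinary compact quantum group, the bosonisation. We call $(A,\Delta)$ *Kac* if its bosonisation is of Kac type.

Let $G$ be a simply connected compact simple Lie group. We use the weight lattice $P$, the dominant weights $P^+$, the simple roots $\alpha_i$ and fundamental weights $\omega_i$ ($i\in I$), and the irreducible characters $\mathrm{ch}_\lambda$. Short roots have $(\alpha,\alpha)=2$.

We say that $(A,\Delta)$ has *type $G$* if its irreducible representations, taken up to shifts of the grading, are labelled bijectively by *types* $\lambda\in P^+$ so that:

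- an irreducible of type $\lambda$ has dimension $\mathrm{ch}_\lambda(1)$;
- the number of summands of type $\nu$ in a tensor product of irreducibles of types $\lambda,\mu$ is the multiplicity of $\mathrm{ch}_\nu$ in $\mathrm{ch}_\lambda\mathrm{ch}_\mu$.

**Definition.** A *datum* $\mathbf q=(t,(n_i),(\chi_i))$ consists of $t>0$, elements $n_i\in\Gamma$, and homomorphisms $\chi_i:P\to\mathbb C^\times$ with $|\chi_i(\lambda)|=t^{(\alpha_i,\lambda)}$, such that the matrix
$$q_{ij}=\chi_i(\alpha_j)\,\overline{\beta(n_i,n_j)}$$
is Hermitian with positive diagonal entries.

**Theorem.** *Fix $G$, $S$ and $\beta$.*

1. *Every datum $\mathbf q$ defines a braided compact quantum group $G_{\mathbf q}$ of type $G$ over $(S,\beta)$. It is Kac if and only if $t=1$.*
2. *Every non-Kac braided compact quantum group of type $G$ over $(S,\beta)$ is isomorphic to some $G_{\mathbf q}$ with $t<1$.*
3. *For $t,t'<1$, we have $G_{\mathbf q}\cong G_{\mathbf q'}$ if and only if some Dynkin diagram automorphism $\sigma$ satisfies $n'_{\sigma i}=n_i$ and $\chi'_{\sigma i}(\omega_{\sigma j})=\chi_i(\omega_j)$ for all $i,j$.*

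Isomorphisms are required to be $S$-equivariant.

**Corollary A.** *Let $S=\mathbb T$ and $\beta(k,l)=\zeta^{kl}$.*

1. *If $q\in\mathbb C^\times$ and $\zeta=q/\bar q$, then for every $G$ there is a datum with $t=|q|$ and all $n_i=-1$, which for $G=\mathrm{SU}(2)$ gives the braided $\mathrm{SU}_q(2)$ of [KMRW].*
2. *For any $\zeta$, the non-Kac braided compact quantum groups of type $\mathrm{SU}(2)$ are exactly the $\mathrm{SU}_q(2)$ with generators graded by $\deg\alpha=0$, $\deg\gamma=m\in\mathbb Z$, where $0<|q|<1$ and $\zeta^{m^2}=q/\bar q$. They are pairwise non-isomorphic.*

**Corollary B.** *Every ordinary non-Kac compact quantum group with the fusion rules and dimensions of $G$ is a twist of a Drinfeld–Jimbo deformation of $G$ by a $\mathbb T$-valued 2-cochain on $P$ whose coboundary descends to the dual of the centre of $G$.*

### Previous results and what is new

The main theorem of [KMRW] is the case $G=\mathrm{SU}(2)$ of Corollary A(1). This example is studied further in [KS]. Braided free orthogonal and unitary quantum groups were constructed in [MR, BJR]. Habbestad and Neshveyev [HN] unified these constructions through Majid's transmutation, which applies to any compact quantum group with a compact abelian subgroup. Algebraic braided versions of $\mathrm{SL}_n$ appear in [BC].

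The classification problem for ordinary quantum groups goes back to Woronowicz [Wo]. The best result we know is due to Neshveyev and Yamashita [NY2]. They classify the non-Kac quantum groups of type $\mathrm{SU}(n)$, using the Kazhdan–Wenzl theorem [KW]. For other $G$ they must *assume* that the representation category is a twist of the Drinfeld–Jimbo category. Whether this assumption is automatic is raised as an open question in [NY3].

Parts 2 and 3 of the Theorem are the main new results. Corollary B removes that assumption for non-Kac quantum groups, and to our knowledge it is new outside type A. Part 1 is close to what follows by combining [HN] with the twists of [NY1]. We prove it directly because we need the exact parametrisation. We do not classify the Kac case, which is considered intractable already for ordinary quantum groups of type $\mathrm{SU}(n)$ (see the introduction of [NY2]).

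The proof uses no classification of tensor categories. Recovering a subgroup by tensoring with large representations is inspired by the Poisson boundary results of [To, NY2]. Extracting generators from Cartan components follows the spirit of [KL]. Asymptotics like (6.1) below are studied, for the Drinfeld–Jimbo deformations themselves, in [BGN].

## 2. Preliminaries

### 2.1. Compact quantum groups

Representations are finite-dimensional and unitary. We use Woronowicz's Tannaka–Krein theorem and the following facts from [NT, Chapters 1–2].

Every representation $X$ of a compact quantum group $\mathbb G$ carries a positive invertible operator $\rho_X$ implementing the square of the antipode. This family is *natural*, meaning that it commutes with intertwiners. It satisfies $\rho_{X\otimes Y}=\rho_X\otimes\rho_Y$ and $d(X):=\operatorname{Tr}\rho_X=\operatorname{Tr}\rho_X^{-1}$. Kac type means $\rho=1$.

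The formula $\operatorname{tr}f=\operatorname{Tr}(\rho_Xf)$ defines a positive trace on the intertwiner algebra $\operatorname{End}(X)$. The partial traces $\mathrm{id}\otimes\operatorname{Tr}(\rho_Y\,\cdot)$ and $\operatorname{Tr}(\rho_X^{-1}\,\cdot)\otimes\mathrm{id}$ are implemented by standard solutions of the conjugate equations. They map $\operatorname{End}(X\otimes Y)$ to $\operatorname{End}(X)$ and $\operatorname{End}(Y)$, respectively, and preserve $\operatorname{tr}$.

### 2.2. Bosonisation

We recall the standard dictionary; see [MRW, §6], [KMRW, §6] and [HN, §1].

The bosonisation $\mathbb G$ of $(A,\Delta)$ has C\*-algebra $A\rtimes\Gamma$. It is generated by $A$ and group-like unitaries $z^n$ with $az^n=\beta(\deg a,n)z^na$. Its comultiplication on $A$ is $\psi\circ\Delta$, where
$$\psi(j_1(a)j_2(b))=az^{\deg b}\otimes b.$$
The dual action and the counit give a Hopf \*-homomorphism $\pi:\operatorname{Pol}(\mathbb G)\to\mathbb C\Gamma$ fixing every $z^n$. Through $\pi$, representations are graded by $\Gamma$; we call this grading the *degree*. Let $\mathbb C_n$ be the one-dimensional representation $z^n$. The commutation relation says that
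$$\mathbb C_n\otimes X\to X\otimes\mathbb C_n,\qquad 1\otimes x\mapsto\beta(\deg x,n)\,x\otimes1 \tag{2.1}$$
is an intertwiner for every $X$.

Conversely, take a triple $(\operatorname{Pol}(\mathbb G),z,\pi)$ for which the maps (2.1) are intertwiners. Put
$$\mathcal A=\{a:(\mathrm{id}\otimes\pi)\Delta_{\mathbb G}(a)=a\otimes1\}.$$
This \*-algebra is spanned by the entries of the unitary matrices $u_{kl}=\tilde u_{kl}z^{-m_l}$, where $\tilde u$ is a representation of $\mathbb G$ in an orthonormal basis of degrees $m_k$. It is graded by $(\pi\otimes\mathrm{id})\Delta_{\mathbb G}$, with $\deg u_{kl}=m_k-m_l$.

By (2.1), $\psi$ embeds the algebraic twisted tensor square of $\mathcal A$ as a \*-algebra. Hence $\Delta=\psi^{-1}\Delta_{\mathbb G}$ is a \*-homomorphism on $\mathcal A$, and $\Delta(u)=j_1(u)j_2(u)$. It extends to the enveloping C\*-algebra $A$. This formula gives equivariance and coassociativity. Cancellation follows from $j_1(u)=\Delta(u)j_2(u)^*$ and $j_2(u)=j_1(u)^*\Delta(u)$. Since $\operatorname{Pol}(\mathbb G)=\bigoplus_n\mathcal Az^n$, bosonising $(A,\Delta)$ returns the triple.

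Our models will have polynomial growth and hence be coamenable [BV]. In that case $\operatorname{Pol}(\mathbb G)$ has only one C\*-completion as a compact quantum group. The algebra $A$ is the closure of $\mathcal A$ in it, as one sees by applying the conditional expectation $A\rtimes\Gamma\to A$. It therefore suffices to prove the Theorem for triples.

### 2.3. Characters

Write $\lambda_i=\langle\lambda,\alpha_i^\vee\rangle$ and $\delta=\sum_i\omega_i$. Let $W$ be the Weyl group, $w\cdot\lambda=w(\lambda+\delta)-\delta$, and let $\operatorname{ht}$ be the linear functional with $\operatorname{ht}\alpha_i=1$. Let $T$ be the maximal torus, $\Phi$ the root system, and $\mathfrak a=\operatorname{Hom}(P,\mathbb R)$. An element $h\in\mathfrak a$ is dominant if all $\alpha_i(h)\ge0$.

For $J\subseteq I$, let $L_J\supseteq T$ be the compact Levi subgroup, with roots $\Phi_J$ and irreducible characters $\mathrm{ch}^J_\xi$. Put $\eta_J=\sum_{k\notin J}\omega_k$ and $W^J=\{w:w^{-1}\Phi_J^+\subseteq\Phi^+\}$. Weyl's formula gives
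$$\mathrm{ch}_\lambda\prod_{\alpha\in\Phi^+\setminus\Phi_J}(1-e^{-\alpha})=\sum_{w\in W^J}(-1)^{l(w)}\mathrm{ch}^J_{w\cdot\lambda}. \tag{2.2}$$
For a reduced expression $w=s_{k_1}\cdots s_{k_l}\in W^J$,
$$\nu-w\nu=\sum_m\nu_{k_m}\,s_{k_1}\cdots s_{k_{m-1}}\alpha_{k_m}, \tag{2.3}$$
and all the roots in this sum lie in $\Phi^+\setminus\Phi_J$.

Let $x=se^h$, where $s\in T$ and $h$ is dominant with $\alpha_k(h)>0$ for $k\notin J$. For $\lambda=n\eta_J+\xi$, formula (2.3) shows that the terms $w\ne1$ of (2.2) at $x$ are exponentially smaller than $e^{n\eta_J(h)}$. Thus
$$\lim_{n\to\infty}\mathrm{ch}_{n\eta_J+\xi}(x)/\mathrm{ch}_{n\eta_J}(x)=\mathrm{ch}^J_\xi(x). \tag{2.4}$$
We also use a standard consequence of Weyl's formula. If a character $f$ of $G$ restricts to $\sum_\xi m(\xi)\mathrm{ch}^J_\xi$, then
$$\mathrm{ch}_{n\eta_J}\,f=\sum_\xi m(\xi)\,\mathrm{ch}_{n\eta_J+\xi}\qquad(n\gg0). \tag{2.5}$$
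For $J=\emptyset$, this holds with $n\delta$ replaced by any *deep* weight, that is, one whose coordinates are all sufficiently large.

## 3. Existence

Put $\Lambda=P\times\Gamma$ and $\Lambda^+=P^+\times\Gamma$, and identify $P$ with $P\times\{0\}$. For $\xi\in\Lambda$, expressions such as $\xi_i$ and $\xi(h)$ refer to the $P$-component. Given a datum, define
$$a_i=(\alpha_i,n_i),\qquad t_i=t^{(\alpha_i,\alpha_i)/2},\qquad K_i(\lambda,n)=\chi_i(\lambda)\overline{\beta(n_i,n)},\qquad H_i(\xi)=\frac{t_i^{2\xi_i}-1}{t_i^{-2}-1}.$$
For $t=1$, such quotients are read as limits. We have $K_i(a_j)=q_{ij}$ and $|K_i(\xi)|=t_i^{\xi_i}$. Functions on $\Lambda$ act diagonally on $\Lambda$-graded spaces, and we call such a grading the *weight*.

Let $\mathcal C_{\mathbf q}$ be the category of finite-dimensional $\Lambda$-graded Hilbert spaces with operators $E_i$ of weight $a_i$ satisfying
$$E_j^*E_i-q_{ij}E_iE_j^*=\delta_{ij}H_i. \tag{3.1}$$
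Morphisms preserve weights and commute with all $E_i,E_i^*$. On tensor products, weights add and
$$E_i=E_i\otimes1+K_i\otimes E_i. \tag{3.2}$$

To see that (3.2) preserves (3.1), let $N_{ij}$ be the difference of the two sides of (3.1). We have $E_j^*K_i=q_{ij}K_iE_j^*$ and $\bar K_jE_i=\bar q_{ji}E_i\bar K_j$. Since $\bar q_{ji}=q_{ij}$, the cross terms cancel, and on a tensor product
$$N_{ij}=N_{ij}\otimes1+K_i\bar K_j\otimes N_{ij}. \tag{3.3}$$

**Simple objects.** Consider more generally finite-dimensional graded vector spaces satisfying (3.1), with independent operators $F_j$ of weight $-a_j$ in place of $E_j^*$.

The $a_j$ are independent over $\mathbb Z$, and $\mathbb T$ is divisible. So there are homomorphisms $\varphi_i:\Lambda\to\mathbb C^\times$ with $|\varphi_i|=|K_i|^{-1/2}$ such that $\varphi_i(a_j)$ has argument $-\arg q_{ij}$ for $i<j$ and argument $0$ for $i\ge j$. They satisfy
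$$\varphi_i(a_j)\overline{\varphi_j(a_i)}=q_{ij}^{-1}. \tag{3.4}$$
For $E_i'=t_i^{-1/2}E_i\varphi_i$ and $F_i'=t_i^{-1/2}\bar\varphi_iF_i$, relation (3.1) becomes
$$[E_i',F_j']=\delta_{ij}\frac{t_i^{\xi_i}-t_i^{-\xi_i}}{t_i-t_i^{-1}}\quad\text{on weight }\xi.$$
The quantum Serre relations follow from finite dimensionality. Indeed, for $i\ne j$, the operator $E_j'$ is a lowest weight vector of weight $\langle\alpha_j,\alpha_i^\vee\rangle$ for the adjoint action of the $i$-th quantum $\mathfrak{sl}_2$. The argument for $F_j'$ is symmetric.

Our spaces are thus type 1 modules over $U_t(\mathfrak g)$. For $t>0$ these are completely reducible, and the irreducibles have the classical characters and admit inner products with orthogonal weight spaces and $F_i'=E_i'^*$ ([NT, §2.4], after rescaling the generators). A homogeneous basis of the space of highest weight vectors decomposes a module into graded irreducibles. The grading of each is determined by its highest weight in $\Lambda^+$. So every module is unitarisable, and the simple objects of $\mathcal C_{\mathbf q}$ are indexed by $\Lambda^+$.

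**Reconstruction.** By (3.3), the relations are skew-primitive. The antipode $E_i\mapsto-K_i^{-1}E_i$, $F_i\mapsto-\bar K_i^{-1}F_i$ therefore makes the dual of a module a module. It is unitarisable, so $\mathcal C_{\mathbf q}$ is rigid. Tannaka–Krein duality gives a compact quantum group $\mathbb G$.

The objects of highest weight $(0,n)$ give the elements $z^n$, and the $\Gamma$-component of the weight gives $\pi$. The maps (2.1) are intertwiners because $K_i(0,n)\beta(n_i,n)=1$. Section 2.2 now produces $G_{\mathbf q}$. It has type $G$ because the $P$-characters are classical and multiplicative. Growth is polynomial because $X^{\otimes k}$ has polynomially many distinct weights, with $P$-components of size $O(k)$.

Finally, the square of the antipode fixes the characters of $\Lambda$ and sends $E_i$ to $K_i^{-1}E_iK_i$. Hence $\rho$ preserves weights and
$$\rho E_i\rho^{-1}=t_i^{-2}E_i. \tag{3.5}$$
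Thus $\mathbb G$ is Kac exactly when $t=1$. This proves part 1. ∎

## 4. The spectrum of $\rho$

In Sections 4–7, $\mathbb G$ is the bosonisation of an arbitrary non-Kac braided compact quantum group of type $G$.

**Lemma 4.1.** *There is a dominant $h\ne0$ such that the eigenvalues of $\rho$ on an irreducible of type $\lambda$ are the $e^{\xi(h)}$, where $\xi$ runs through the weights of $\mathrm{ch}_\lambda$ with multiplicity.*

*Proof.* We first recall why a homomorphism from the representation ring of $G$ to $\mathbb C$ that is positive on all $\mathrm{ch}_\lambda$ is evaluation at some $e^h$ (compare [Bi]). It is evaluation at some $se^h$ with $s\in T$ and $h$ dominant. Let $J=\{j:\alpha_j(h)=0\}$. By (2.4), every irreducible character of $L_J$ is nonnegative at $s$.

If $s\ne1$, choose a nonzero continuous class function $\phi\ge0$ on $L_J$ with support so small that $(\phi*\phi^*)(s)=0$. The character expansion of $\phi*\phi^*$ converges absolutely, has nonnegative coefficients, and has a positive constant term. This is a contradiction, so $s=1$.

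Now $\rho=1$ on $\mathbb C_n$, so for $y>0$ the number $\operatorname{Tr}\rho_X^y$ depends only on the type $\lambda$ of $X$. By the above, it equals $\mathrm{ch}_\lambda(e^{h_y})$ for some dominant $h_y$. If $X_n$ has type $n\lambda$, its dimension grows polynomially, and therefore
$$\lambda(h_y)=\lim_n\tfrac1n\log\operatorname{Tr}\rho_{X_n}^y=y\lim_n\tfrac1n\log\|\rho_{X_n}\|.$$
So $h_y=yh$ with $h=h_1$. The traces of all powers determine the eigenvalues. Since $\rho\ne1$, we have $h\ne0$. ∎

In particular, an irreducible of type $\lambda$ has quantum dimension $d(\lambda)=\mathrm{ch}_\lambda(e^h)$.

## 5. The element $h$ is regular

We derive a difference equation for $\log d$ and show that it fails for singular $h$.

For irreducibles $Y,Z$ of types $\lambda,\eta$, the *Cartan component* of $Y\otimes Z$ is its unique summand of type $\lambda+\eta$. Let $c_{YZ}$ be the projection onto it.

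Fix $\xi\in P$, and let $\mu$ be the dominant weight in $W\xi$. Take irreducibles $X,Y,Z$ of types $\mu,\lambda,\delta$, with $\lambda$ deep. Inside the part of $X\otimes Y\otimes Z$ of type $\lambda+\delta+\xi$, define two projections:

- $p$ projects onto the part where $Y\otimes Z$ has type $\lambda+\delta$;
- $r$ projects onto the part where $X\otimes Y$ has type $\lambda+\xi$.

Both are minimal in $\operatorname{End}(X\otimes Y\otimes Z)$, because the extremal weight $\xi$ has multiplicity one. Put
$$\theta_\xi(\lambda)=\|pr\|^2,\qquad\text{so that}\qquad prp=\theta_\xi(\lambda)\,p.$$
This number depends only on the types. Replacing $X$ by $\mathbb C_n\otimes X$, or $Z$ by $Z\otimes\mathbb C_n$, changes nothing. Replacing $Y$ by $\mathbb C_n\otimes Y$ has the same effect as replacing $X$ by $X\otimes\mathbb C_n\cong\mathbb C_n\otimes X$.

**Lemma 5.1.** *For fixed $\xi,\xi'$ and all deep $\lambda$:*

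*(a) $\theta_\xi(\lambda)>0$.*

*(b) If $\xi,\xi'$ lie in a common closed Weyl chamber, then $\theta_{\xi+\xi'}(\lambda)=\theta_{\xi'}(\lambda)\,\theta_\xi(\lambda+\xi')$.*

*(c) If $\xi$ is dominant, then $\theta_\xi(\lambda)=1$. If $-\xi$ is dominant, then*
$$\theta_\xi(\lambda)=\frac{d(\lambda+\xi)\,d(\lambda+\delta)}{d(\lambda)\,d(\lambda+\xi+\delta)}.$$

*Proof.* (a) For the moment allow arbitrary types $\lambda$ for $Y$ and $\eta$ for $Z$. Let $b\in\operatorname{End}(X\otimes Y)$ act on summands of type $\nu$ by $\operatorname{ht}(\nu-\lambda)$. The function
$$M(\lambda)=\frac{\operatorname{tr}b}{d(\mu)d(\lambda)}$$
is bounded on $P^+$, since $\nu-\lambda$ is always a weight of $\mathrm{ch}_\mu$.

Let $b'\in\operatorname{End}(X\otimes Y\otimes Z)$ act on summands of type $\nu$ by $\operatorname{ht}(\nu-\lambda-\eta)$. Then $b\otimes1-b'$ is positive with integer eigenvalues. Its kernel is the sum of the Cartan components of $Y'\otimes Z$, for the irreducible summands $Y'$ of $X\otimes Y$. Put $c=1\otimes c_{YZ}$. The partial trace of $c_{YZ}$ over $Z$ is scalar, so
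$$M(\lambda)-M(\lambda+\eta)=\frac{\operatorname{tr}\big(c\,(b\otimes1-b')\big)}{\operatorname{tr}c}\ge0.$$
Being bounded and monotone, $M(\lambda)$ converges as all coordinates of $\lambda$ tend to infinity.

Now take $\eta=\delta$ and $\lambda$ deep. Since $p\le c$,
$$M(\lambda)-M(\lambda+\delta)\ge\frac{\operatorname{tr}(p(1-r))}{\operatorname{tr}c}=(1-\theta_\xi(\lambda))\frac{d(\lambda+\delta+\xi)}{d(\mu)d(\lambda+\delta)}\ge\frac{1-\theta_\xi(\lambda)}{d(\mu)^2}.$$
The last step uses $d(\lambda+\delta)\le d(\mu)d(\lambda+\delta+\xi)$, which follows from Frobenius reciprocity. Hence $\theta_\xi(\lambda)\to1$.

(b) Let $X'$ correspond to $\xi'$. Work in the part of $X\otimes X'\otimes Y\otimes Z$ of type $\lambda+\delta+\xi+\xi'$. Define projections by the following conditions:

- $p_1$: $Y\otimes Z$ has type $\lambda+\delta$;
- $p'$: $X'\otimes Y\otimes Z$ has type $\lambda+\delta+\xi'$;
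- $p''$: $X'\otimes Y$ has type $\lambda+\xi'$;
- $p_3$: $X\otimes X'\otimes Y$ has type $\lambda+\xi+\xi'$.

The weight $\xi+\xi'$ is extremal, of multiplicity one, in the product of the classical characters corresponding to $X$ and $X'$. Hence $p_1$ and $p_3$ are minimal, both lie under $c_{XX'}\otimes1\otimes1$, and $p_1\le p'$, $p_3\le p''$. The projections $p',p''$ commute, and $p_2=p'p''$ is minimal. Thus $p_1p_3=p_1p_2p_3$, and
$$\|p_1p_3\|^2=\|p_1p_2\|^2\,\|p_2p_3\|^2.$$
These three squared norms are $\theta_{\xi+\xi'}(\lambda)$, $\theta_{\xi'}(\lambda)$ and $\theta_\xi(\lambda+\xi')$, respectively.

(c) For dominant $\xi$, both $p$ and $r$ project onto the unique summand of highest type.

Suppose $-\xi$ is dominant, and let $Y'\subseteq X\otimes Y$ have type $\lambda+\xi$. The conjugate $\bar X$ has type $-\xi$. So Frobenius reciprocity gives an isometry $a:Y\to\bar X\otimes Y'$ onto the Cartan component. For a standard solution $R:\mathbb C\to X\otimes\bar X$, the map
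$$\iota=\big(d(\lambda+\xi)/d(\lambda)\big)^{1/2}(1\otimes a^*)(R\otimes1):Y'\to X\otimes Y$$
is an isometry. The operator $(\iota^*\otimes1)(1\otimes c_{YZ})(\iota\otimes1)$ is $d(\lambda+\xi)/d(\lambda)$ times the partial trace over $\bar X$ of $(a\otimes1)c_{YZ}(a^*\otimes1)$. The latter projection selects the summand of highest type in $\bar X\otimes Y'\otimes Z$, so it lies under $1\otimes c_{Y'Z}$. Its partial trace is therefore
$$\frac{d(\lambda+\delta)}{d(\lambda+\xi+\delta)}\,c_{Y'Z}.$$
Since $r=(\iota\otimes1)c_{Y'Z}(\iota^*\otimes1)$, the formula follows. ∎

**Proposition 5.2.** *We have $\alpha_i(h)>0$ for all $i$.*

*Proof.* Suppose that $J=\{j:\alpha_j(h)=0\}$ is nonempty. Since $h\ne0$ and the Dynkin diagram is connected, there are adjacent vertices $i\notin J$ and $j\in J$. Put $\kappa=\alpha_i(h)>0$.

*A difference equation.* Subdivide the segment from $\omega_j$ to $-\omega_i$ where it crosses root hyperplanes, and clear denominators. This gives weights
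$$\xi^0=N\omega_j,\ \xi^1,\ \dots,\ \xi^m=-N\omega_i.$$
Consecutive ones lie in a common closed chamber, and $(\xi^k)_i<0$ for $k\ge1$.

Let $\tau_\xi f(\lambda)=f(\lambda+\xi)$. By Lemma 5.1(a) and (b), used in both orders, weights in a common chamber satisfy
$$(\tau_\xi-1)\log\theta_{\xi'}=(\tau_{\xi'}-1)\log\theta_\xi$$
at deep arguments. Since $\log\theta_{\xi^0}=0$, induction on $l$ gives $\prod_{k<l}(\tau_{\xi^k}-1)\log\theta_{\xi^l}=0$. Taking $l=m$ and using Lemma 5.1(c), we get
$$\mathcal D\log d=0\ \text{ at deep weights},\qquad \mathcal D=(\tau_\delta-1)\prod_{k=0}^m(\tau_{\xi^k}-1). \tag{5.1}$$

*A term that survives.* Put $\Pi(\lambda)=\prod_{\alpha\in\Phi_J^+}\langle\lambda+\delta,\alpha^\vee\rangle$. Formula (2.2) and the dimension formula for $L_J$ give
$$d(\lambda)=\mathrm{const}\cdot\Pi(\lambda)e^{\lambda(h)}\sum_{w\in W^J}(-1)^{l(w)}\frac{\Pi(w\cdot\lambda)}{\Pi(\lambda)}e^{-(\lambda-w\cdot\lambda)(h)}.$$
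The term $w=s_i$ of the sum is $-f(\lambda)e^{-\kappa\lambda_i}$, where $f(\lambda)=e^{-\kappa}\Pi(s_i\cdot\lambda)/\Pi(\lambda)$.

Since $s_i\alpha_j\notin\Phi_J$, the rational function $f$ has a pole along $\lambda_j=-1$. Therefore $(\tau_{\xi^0}-1)f\ne0$, as otherwise $f$ would have infinitely many polar hyperplanes. Each other factor of $\mathcal D$ acts on the coefficient of $e^{-\kappa\lambda_i}$ as $e^{-\kappa\xi_i}\tau_\xi-1$, with $\xi_i\ne0$. This operator is injective on rational functions, because $\tau_\xi g/g\to1$ along a generic ray for any rational $g\ne0$. Hence
$$\mathcal D(fe^{-\kappa\lambda_i})=\tilde fe^{-\kappa\lambda_i}$$
with $\tilde f$ rational and nonzero.

*The contradiction.* The strictly dominant weights $\nu$ with $\nu_k\alpha_k(h)>\kappa\nu_i$ for all $k\notin J\cup\{i\}$ are Zariski dense. Choose one for which $n\mapsto\tilde f(n\nu)$ is a well-defined nonzero rational function. By (2.3), $(\nu-w\nu)(h)>\kappa\nu_i$ for all $w\in W^J\setminus\{1,s_i\}$. So, for some $\varepsilon>0$ and $\lambda=n\nu+O(1)$,
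$$\log d(\lambda)=\mathrm{const}+\lambda(h)+\log\Pi(\lambda)-f(\lambda)e^{-\kappa\lambda_i}+O(e^{-(\kappa\nu_i+\varepsilon)n}).$$
The operator $\mathcal D$ kills affine functions. Thus (5.1) at $n\nu$ reads
$$0=\log g(n)-\tilde f(n\nu)e^{-\kappa\nu_in}+O(e^{-(\kappa\nu_i+\varepsilon)n})$$
for a rational function $g$. It follows that $g(n)-1$ decays exponentially, so $g=1$. Then $\tilde f(n\nu)$ decays exponentially, which is impossible for a nonzero rational function. ∎

By Proposition 5.2, the largest eigenvalue of $\rho$ on each irreducible is simple. Its eigenvector is homogeneous: $\rho$ preserves degrees, because the antipode of $\mathbb C\Gamma$ is involutive.

We can therefore label the irreducibles as $V_\lambda$, $\lambda\in\Lambda^+$. The $P$-component of $\lambda$ is the type, and the $\Gamma$-component is the degree of a top unit eigenvector $v_\lambda$. The vector $v_\lambda\otimes v_\mu$ spans the top eigenspace of $V_\lambda\otimes V_\mu$. It thus lies in the Cartan component, which is isomorphic to $V_{\lambda+\mu}$.

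## 6. Levi subgroups

Fix $J\subseteq I$ and put $\eta=\eta_J$. Let $\ell\in\mathfrak a$ satisfy $\alpha_j(\ell)=0$ for $j\in J$ and $\alpha_k(\ell)>0$ for $k\notin J$. Suppose that $D$ is a natural family of self-adjoint operators with the following properties:

- $D$ commutes with $\rho$, and $D_{X\otimes Y}=D_X\otimes1+1\otimes D_Y$;
- the joint eigenvalues of $(\log\rho,D)$ on $V_\lambda$ are $(\xi(h),\xi(\ell))$, where $\xi$ runs through the weights of $\mathrm{ch}_\lambda$ with multiplicity.

Let $V_\lambda^J$ be the top eigenspace of $D$ in $V_\lambda$. It has eigenvalue $\lambda(\ell)$ and dimension $\mathrm{ch}^J_\lambda(1)$. In particular, $V^J_{n\eta}=\mathbb Cv_{n\eta}$.

Let $Z_n(X)\subseteq V_{n\eta}\otimes X$ be the sum of these top eigenspaces over all irreducible summands. For $f\in\operatorname{Hom}(V_{n\eta}\otimes X,V_{n\eta}\otimes Y)$, define the *compression*
$$\hat f=(v_{n\eta}^*\otimes1)f(v_{n\eta}\otimes1):X\to Y.$$

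**Proposition 6.1.** *There is a closed quantum subgroup $\mathbb K_J$ of $\mathbb G$ with these properties.*

*(a) Its intertwiners between representations of $\mathbb G$ are exactly the compressions, for all $n\ge0$.*

*(b) The $V_\lambda^J$, $\lambda\in\Lambda^+$, are pairwise inequivalent irreducible representations of $\mathbb K_J$.*

*(c) For large $n$, orthogonal projection is an isomorphism $Z_n(X)\to v_{n\eta}\otimes X$ of representations of $\mathbb K_J$.*

*Proof.* **Step 1.** Let $p_n$ be the projection onto $Z_n(X)$. We claim that
$$\|p_n-v_{n\eta}v_{n\eta}^*\otimes1\|\to0. \tag{6.1}$$
Write the classical character corresponding to $X$ as $\sum m(\xi)\mathrm{ch}^J_\xi$. By (2.5), for large $n$ the product $V_{n\eta}\otimes X$ has $m(\xi)$ summands of type $n\eta+\xi$. In particular, $\dim Z_n(X)=\dim X$. Let $b_n$ act on these summands by $\xi(\ell)$.

Choose an orthonormal basis $x_k$ of $X$ with $\rho x_k=\rho_kx_k$ and $Dx_k=s_kx_k$. The vector $y_k=v_{n\eta}\otimes x_k$ has $D$-eigenvalue $n\eta(\ell)+s_k$. Its component of type $n\eta+\xi$ vanishes if $\xi(\ell)<s_k$, and lies in $Z_n(X)$ if $\xi(\ell)=s_k$. Hence, for some $\varepsilon>0$ independent of $n$,
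$$\langle b_ny_k,y_k\rangle-s_k\ge\varepsilon\|(1-p_n)y_k\|^2.$$
On the other hand, the partial trace of $b_n$ over $X$ is scalar. By (2.4),
$$\sum_k\rho_k\langle b_ny_k,y_k\rangle=\sum_\xi m(\xi)\xi(\ell)\frac{d(n\eta+\xi)}{d(n\eta)}\longrightarrow\sum_\xi m(\xi)\xi(\ell)\,\mathrm{ch}^J_\xi(e^h)=\sum_k\rho_ks_k.$$
So $\|(1-p_n)y_k\|\to0$ for all $k$. The two projections in (6.1) have equal rank, so the claim follows. The same estimates give $\hat b_n\to D_X$.

**Step 2.** We show that the compressions form a tensor category. Let $f\in\operatorname{Hom}(V_{m\eta}\otimes X,V_{m\eta}\otimes Y)$, and suppose $\lambda-m\eta\in\Lambda^+$. An isometric intertwiner $j:V_\lambda\to V_{\lambda-m\eta}\otimes V_{m\eta}$ maps $V^J_\lambda$ into the top $D$-eigenspace $V^J_{\lambda-m\eta}\otimes v_{m\eta}$. Consider
$$f_\lambda=(j^*\otimes1)(1\otimes f)(j\otimes1)\in\operatorname{Hom}(V_\lambda\otimes X,V_\lambda\otimes Y).$$
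It has norm at most $\|f\|$, and its corner $V_\lambda^J\otimes X\to V_\lambda^J\otimes Y$ equals $1\otimes\hat f$.

Taking $\lambda=n\eta$ shows that the spaces of compressions increase with $n$. Their union $\mathcal H(X,Y)$ is a finite-dimensional vector space, hence closed. These spaces contain the $\mathbb G$-intertwiners and the operators $D_X$. They are clearly stable under adjoints and under $\hat f\mapsto\hat f\otimes1$.

Intertwiners commute with the projections $p_n$. So (6.1) gives
$$f_{n\eta}(v_{n\eta}\otimes x)=v_{n\eta}\otimes\hat fx+o(1).$$
Thus the compression of $f'_{n\eta}f_{n\eta}$ tends to $\hat f'\hat f$, and $\mathcal H$ is stable under composition.

Finally, given $X'$, decompose $V_{n\eta}\otimes X'=\bigoplus V_\lambda$ orthogonally. For large $n$, all these $\lambda$ satisfy $\lambda-m\eta\in\Lambda^+$. The intertwiner $F_n=\bigoplus f_\lambda$ has norm at most $\|f\|$, and
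$$(p_n\otimes1)F_n(p_n\otimes1)=p_n\otimes\hat f,$$
where $p_n$ now projects onto $Z_n(X')$. By (6.1), $\hat F_n\to1_{X'}\otimes\hat f$.

So $\mathcal H$ is a concrete C\*-tensor category containing $\operatorname{Rep}\mathbb G$, with the same objects. Adding subobjects and applying Tannaka–Krein duality gives $\mathbb K_J$ satisfying (a).

**Step 3.** Since $D$ is a $\mathbb K_J$-intertwiner, each $V_\lambda^J$ is a subrepresentation. Comparing top $D$-eigenspaces and their dimensions shows that $v_{n\eta}\otimes V^J_\lambda$ lies in the Cartan component $V_{n\eta+\lambda}$. Hence the corner $V_\lambda^J\to V_\mu^J$ of a compression is induced by an element of $\operatorname{Hom}(V_{n\eta+\lambda},V_{n\eta+\mu})$. Schur's lemma gives (b).

The projection in (c) is equivariant, and it is bijective for large $n$ by (6.1). ∎

**Corollary 6.2.** *Representations of $\mathbb G$ have natural orthogonal weight gradings $X=\bigoplus_{\xi\in\Lambda}X(\xi)$, additive under tensor products. For large $n$,*
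$$X(\xi)=\{(v_{n\delta}^*\otimes1)\phi(v_{n\delta+\xi}):\phi\in\operatorname{Hom}(V_{n\delta+\xi},V_{n\delta}\otimes X)\}. \tag{6.2}$$
*On $X(\xi)$, the operator $\rho$ equals $e^{\xi(h)}$ and the degree is the $\Gamma$-component of $\xi$. The vector $v_\lambda$ has weight $\lambda$, and the $P$-character of $V_\lambda$ is classical.*

*Proof.* By Proposition 5.2, we may apply Proposition 6.1 with $J=\emptyset$, $\ell=h$ and $D=\log\rho$. The lines $\mathbb Cv_\lambda$ give distinct group-like elements $g_\lambda$ of $\operatorname{Pol}(\mathbb K_\emptyset)$ with $g_\lambda g_\mu=g_{\lambda+\mu}$. So $\lambda\mapsto g_\lambda$ extends to an injective homomorphism on $\Lambda$.

Let $X(\xi)$ be the $g_\xi$-isotypic subspace. Part (c) shows that these subspaces span $X$ and satisfy (6.2). The remaining claims follow from (6.2) and (2.5). ∎

## 7. The Chevalley generators

**Lemma 7.1.** *Fix $i$ and put $t_i=e^{-\alpha_i(h)/2}<1$. There are an element $a_i=(\alpha_i,n_i)\in\Lambda$, a homomorphism $K_i:\Lambda\to\mathbb C^\times$, and a nonzero natural family $E_i$ of weight $a_i$ satisfying (3.2), such that*
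$$|K_i(\xi)|=t_i^{\xi_i},\qquad K_i(a_i)=t_i^2,\qquad E_i^*E_i-t_i^2E_iE_i^*=H_i.$$
*Here $H_i$ is given by the formula in Section 3.*

*Proof.* Apply Proposition 6.1 with $J=\{i\}$ and $D=\xi(\ell)$ on $X(\xi)$. Write $\mathbb K=\mathbb K_J$ and $\omega=\omega_i$. Compressions preserve weights, so all representations of $\mathbb K$ are naturally weight graded.

By parts (b) and (c), the irreducibles of $\mathbb K$ are the $(V^J_{n\eta})^{-1}\otimes V_\lambda^J$. Since $V_\eta^J\otimes V_\lambda^J\cong V^J_{\eta+\lambda}$, they are classified by their highest weights $\xi=\lambda-n\eta$. These are arbitrary elements of $\Lambda$ with $\xi_i\ge0$, and the dimension is $\xi_i+1$.

Put $\Xi=\{\xi\in\Lambda:\xi_i=0\}$, so that $\Lambda=\mathbb Z\omega\oplus\Xi$. Write $\mathbb C_\xi$ for the one-dimensional representation of weight $\xi\in\Xi$. The representation $U=V_\omega^J$ has an orthonormal basis $e_+,e_-$ of weights $\omega$ and $\omega-a$. This defines $a=a_i$.

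**The character $K=K_i$.** For $\xi\in\Xi$, the irreducibles $\mathbb C_\xi\otimes U$ and $U\otimes\mathbb C_\xi$ have the same highest weight. So there is a unique unitary intertwiner of the form
$$\sigma_\xi(1\otimes e_+)=e_+\otimes1,\qquad\sigma_\xi(1\otimes e_-)=K(\xi)\,e_-\otimes1.$$
By uniqueness, $K:\Xi\to\mathbb T$ is a homomorphism.

The orthogonal complement of $V^J_{2\omega}$ in $U\otimes U$ is spanned by a vector $w=x\,e_+\otimes e_-+y\,e_-\otimes e_+$ of weight $\nu=2\omega-a\in\Xi$. The right partial trace of $ww^*$, computed in $V_\omega\otimes V_\omega$, is a $\mathbb K$-intertwiner supported on $U$. It is therefore scalar on $U$, which means $|x|^2e^{-\alpha_i(h)}=|y|^2$. We may thus normalise
$$w=e_+\otimes e_--c\,e_-\otimes e_+,\qquad|c|=t_i.$$
Extend $K$ to $\Lambda$ by $K(\omega)=c$. Then $|K(\xi)|=t_i^{\xi_i}$.

The intertwiner $(1\otimes w^*)(w\otimes1):\mathbb C_\nu\otimes U\to U\otimes\mathbb C_\nu$ multiplies $e_+$ by $-\bar c$ and $e_-$ by $-c$. It is proportional to $\sigma_\nu$. Hence $K(\nu)=c/\bar c$, and $K(a)=c^2/K(\nu)=t_i^2$.

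**The operator $E=E_i$.** A *word* is a tensor product of copies of $U$ and of the $\mathbb C_\xi$. Put $Ee_-=e_+$, $Ee_+=0$, and $E=0$ on each $\mathbb C_\xi$. Define $E$ on words by (3.2).

Then $E$ commutes with the maps $\sigma_\xi$, by the definition of $K$ on $\Xi$. Moreover $Ew=0$, and
$$E(e_-\otimes e_-)=e_+\otimes e_-+\bar c^{-1}e_-\otimes e_+$$
is orthogonal to $w$. So $E$ commutes with $w$ and $w^*$. It also commutes with all these maps tensored with identities.

Let $M_m\subseteq U^{\otimes m}$ be the joint kernel of the maps $w^*$ applied in adjacent positions. It is an $E$-invariant subrepresentation. Its defining equations relate the coefficients of basis tensors that differ by an adjacent transposition, so $\dim M_m\le m+1$. It contains $e_+^{\otimes m}$, which generates the irreducible $V^J_{m\omega}$ of dimension $m+1$. Hence $M_m\cong V^J_{m\omega}$, and the $M_m\otimes\mathbb C_\xi$ list the irreducibles of $\mathbb K$ exactly once. The restrictions of $E$ to them determine a natural family $\tilde E$ on all representations of $\mathbb K$.

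Every word is spanned by the images of intertwiners from the various $M_m\otimes\mathbb C_\xi$ that commute with $E$. To see this, use the maps $\sigma_\xi$ to bring the word into the form $U^{\otimes m}\otimes\mathbb C_\xi$. This space is spanned by $M_m\otimes\mathbb C_\xi$ and the images, under insertions of $w$, of words with $m-2$ copies of $U$. Induction on $m$ proves the assertion.

It follows that $\tilde E=E$ on every word. Every irreducible embeds in a word, so $\tilde E$ satisfies (3.2) on all representations. The relation $E^*E-t_i^2EE^*=H_i$ holds on $U$ and on each $\mathbb C_\xi$. By the computation (3.3) with $j=i$, it holds on all words, and hence everywhere. Now restrict to representations of $\mathbb G$. ∎

**Lemma 7.2.** *Put $q_{ij}=K_i(a_j)$. For $i\ne j$, we have $q_{ij}=\bar q_{ji}$ and $E_j^*E_i=q_{ij}E_iE_j^*$.*

*Proof.* Let $y$ be a lowest weight vector of an irreducible, of weight $\mu$. Let $v$ be a highest weight vector of an irreducible. For weight reasons,
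$$E_j^*y=E_j^*E_iy=0,\qquad E_iv=E_iE_j^*v=0.$$
So (3.2) gives
$$E_iE_j^*(y\otimes v)=\overline{K_j(\mu)}\,E_iy\otimes E_j^*v,\qquad E_j^*E_i(y\otimes v)=\overline{K_j(\mu+a_i)}\,E_iy\otimes E_j^*v. \tag{7.1}$$
Thus the natural family $E_j^*E_i-\bar q_{ji}E_iE_j^*$ kills all such vectors $y\otimes v$.

Let $\mathrm{ev}:\bar V_{n\delta}\otimes V_{n\delta}\to\mathbb C$ be a duality pairing. The functional $v_{n\delta}^*$ equals $\mathrm{ev}(y\otimes\cdot)$ for a lowest weight vector $y$. The vector in (6.2) is therefore the image of $y\otimes v_{n\delta+\xi}$ under the intertwiner $(\mathrm{ev}\otimes1)(1\otimes\phi)$. These vectors span $X$, so
$$E_j^*E_i=\bar q_{ji}E_iE_j^*$$
on every representation. Exchanging $i,j$ and taking adjoints also gives $E_j^*E_i=q_{ij}E_iE_j^*$.

It remains to see that $E_iE_j^*\ne0$. Take $y,v$ in $V_\delta$. The last relation in Lemma 7.1 shows that $E_iy\ne0$ and $E_j^*v\ne0$. Now apply (7.1). ∎

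**Proof of part 2.** The equality $|q_{ij}|=|q_{ji}|$ says that
$$t_i^{\langle\alpha_j,\alpha_i^\vee\rangle}=t_j^{\langle\alpha_i,\alpha_j^\vee\rangle}.$$
The Dynkin diagram is connected, so $t_i=t^{(\alpha_i,\alpha_i)/2}$ for a single $t\in(0,1)$. Since $E_i\ne0$ commutes with the intertwiners (2.1), we have $K_i(0,n)=\overline{\beta(n_i,n)}$. Therefore $\mathbf q=(t,(n_i),(K_i|_P))$ is a datum.

By Corollary 6.2 and Lemmas 7.1–7.2, every representation of $\mathbb G$ is an object of $\mathcal C_{\mathbf q}$. This defines a tensor functor that is the identity on the underlying Hilbert spaces and linear maps. The image of $V_\lambda$ has a classical irreducible $P$-character and highest weight $\lambda$, so it is the simple object with that highest weight.

The functor is thus a bijection on classes of simple objects, and hence an equivalence. It preserves degrees and the objects $\mathbb C_n$. Tannaka–Krein duality identifies the two triples, and Section 2.2 gives $(A,\Delta)\cong G_{\mathbf q}$. ∎

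## 8. Isomorphisms and the corollaries

**Proof of part 3.** Relabelling by a diagram automorphism clearly gives an isomorphism.

Conversely, an isomorphism $G_{\mathbf q}\cong G_{\mathbf q'}$ permutes the types by an automorphism of the representation semiring of $G$. By McMullen's theorem [Mc], every such automorphism is induced by an automorphism of $G$, and hence by a diagram automorphism. After relabelling, we may assume that types are preserved. The datum constructed in Sections 4–7 depends only on the triple and its labelling by types. So it suffices to show that this construction, applied to $G_{\mathbf q}$ with $t<1$, returns $\mathbf q$.

By (3.5), the top eigenvectors of $\rho$ are the highest weight vectors. By (6.2), the reconstructed weights are then the original ones. This recovers the $a_i$.

For $J=\{i\}$, the original operators $E_i$ and $E_i^*$ kill $v_{n\eta_J}$. So the original $E_i$ commutes with all compressions, and in particular with $\sigma_\xi$ and $w$. It is nonzero on $U$. By (3.2), these commutation relations force the original $K_i$ to agree with the reconstructed one on $\Xi$ and on $\omega_i$. This recovers $\chi_i$ and $t$. ∎

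**Proof of Corollary A.** Since $2\operatorname{ht}$ is integer-valued on $P$, we can put
$$t=|q|,\qquad n_i=-1,\qquad\chi_i(\lambda)=|q|^{(\alpha_i,\lambda)}(q/|q|)^{2\operatorname{ht}\lambda}.$$
For $\zeta=q/\bar q$ this gives $q_{ij}=|q|^{(\alpha_i,\alpha_j)}$, so it is a datum.

For $G=\mathrm{SU}(2)$, a general datum is a pair $n_1=-m$, $\chi_1(\omega_1)=q$ with $q^2\zeta^{-m^2}>0$. This condition is equivalent to $\zeta^{m^2}=q/\bar q$.

The basis $e_+,e_-$ of $V_{\omega_1}$ has degrees $0,m$. The vector $e_+\otimes e_--q\,e_-\otimes e_+$ spans a copy of $\mathbb C_m$. For the matrix $\tilde u$ of $V_{\omega_1}$, this gives $\tilde u_{+-}=-q\tilde u_{-+}^*z^m$ and $\tilde u_{--}=\tilde u_{++}^*z^m$. So $\mathcal A$ is generated by the entries of a unitary
$$u=\begin{pmatrix}\alpha&-q\gamma^*\\ \gamma&\alpha^*\end{pmatrix},\qquad\deg\alpha=0,\quad\deg\gamma=m,\quad\Delta(u)=j_1(u)j_2(u).$$
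These are the relations and the comultiplication of [KMRW].

There are no further relations. In the universal \*-algebra, products of at most $N$ generators are spanned by the monomials $\alpha^k\gamma^l\gamma^{*r}$ and $\alpha^{*k}\gamma^l\gamma^{*r}$ of length at most $N$. There are $\sum_{n\le N}(n+1)^2$ of these. Their images span the coefficients of the types $0,\omega_1,\dots,N\omega_1$, a space of exactly this dimension. Parts 2 and 3 of the Theorem now finish the proof. ∎

**Proof of Corollary B.** Take $S$ trivial. By part 2, it suffices to consider $G_{\mathbf q}$. The generators of Section 3 act on tensor products by
$$E_i'\otimes\varphi_i+K_i\varphi_i\otimes E_i'.$$
Replacing $\varphi_i$ and $K_i\varphi_i$ by their absolute values gives the Drinfeld–Jimbo coproduct in its symmetric form.

Let $w_i,w_i':P\to\mathbb T$ be the phases of $\varphi_i$ and $K_i\varphi_i$. By (3.4), $w_i'(\alpha_j)=w_j(\alpha_i)$. This is exactly the compatibility condition for the existence of $\Omega:P\times P\to\mathbb T$ with
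$$\Omega(\lambda+\alpha_i,\mu)=w_i(\mu)\Omega(\lambda,\mu),\qquad\Omega(\lambda,\mu+\alpha_i)=w_i'(\lambda)\Omega(\lambda,\mu).$$
Conjugation by $\Omega$ turns the Drinfeld–Jimbo coproduct into ours. Since $w_i$ and $w_i'$ are characters, the coboundary of $\Omega$ is invariant under the root lattice in each variable. ∎
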